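\documentclass[12pt, a4paper]{amsart}
\usepackage[left=3cm, right=3cm, top=2cm, bottom=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\title[Right-angled groups in products of trees]{Surface groups and right-angled groups\\ in products of locally finite trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\wt}{\mathrm{wt}}

\begin{document}

\begin{abstract}
Let $\TT$ be the trivalent tree and let $\Lambda$ be a finite graph of chromatic number $n$. We show that the right-angled Coxeter and Artin groups defined by $\Lambda$ are isomorphic to discrete, undistorted subgroups of $\Aut(\TT)^n$. In particular, the fundamental group of a closed orientable surface of genus at least $2$ acts freely on $\TT \times \TT$. This answers a question of Fisher, Larsen, Spatzier and Stover. It also follows that all finitely generated Coxeter groups and all cubulated hyperbolic groups, among them the fundamental groups of closed hyperbolic $3$-manifolds, act properly on finite products of trivalent trees. The actions are obtained by a probabilistic construction.
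\end{abstract}
\maketitle

\section{Introduction}

A finitely generated discrete group of automorphisms of a locally finite tree is virtually free. Since the work of D.~Wise \cite{Wise_PhD} and of M.~Burger and S.~Mozes \cite{BuMo}, it has been known that two trees behave very differently from one: a cocompact lattice in $\Aut(T_1) \times \Aut(T_2)$ may even be simple. The new phenomena come from the \textbf{irreducible} groups, namely those whose projections to both factors are non-discrete. Irreducible lattices are plentiful. Indeed P.-E.~Caprace \cite{Cap_radius} proved that, for lattices that are regular on vertices and have sufficiently transitive local actions, irreducibility is automatic outside a sparse set of degrees; see \cite[Section~4]{Cap_survey} for a survey. Once cocompactness is dropped, however, very little is known about which groups can act discretely on a product of locally finite trees. The purpose of this paper is to show that this class of groups is very large.

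An action on a finite product of locally finite trees is \textbf{proper} if its vertex stabilizers are finite. For a subgroup of $\Aut(T_1) \times \dots \times \Aut(T_n)$, this is the same as being discrete. An action of a finitely generated group is \textbf{undistorted} if its orbit maps are quasi-isometric embeddings. Undistorted actions are proper, and proper actions of torsion-free groups are free. We allow edge inversions, and we denote the trivalent tree by $\TT$.

The basic test case was singled out by D.~Fisher, M.~Larsen, R.~Spatzier and M.~Stover \cite{FLSS}, who asked whether the fundamental group of a closed hyperbolic surface can act freely on a finite product of trees of bounded degree. We show that two trees of the smallest possible degree are enough.

\begin{thm}\label{thm:Surface}
The fundamental group of a closed orientable surface of genus at least $2$ is isomorphic to a discrete, undistorted subgroup of $\Aut(\TT) \times \Aut(\TT)$ whose projection to each factor is injective and has non-discrete image.
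\end{thm}

Earlier approaches to this question were arithmetic. It is observed in \cite{FLSS} that a faithful representation in $\mathrm{PGL}_2$ over a global field of positive characteristic would provide a free action on some finite product of locally finite trees. Faithful representations are known over fields of transcendence degree~$2$ (see \cite{FLSS} and the recent paper of J.~Button \cite{But2}), but the associated trees are then locally infinite. Button \cite{But1} has given evidence in favour of a positive answer for surface groups, together with evidence that many right-angled Artin groups admit no such action. The consequences of the Greenberg--Shalom hypothesis drawn by Brody--Fisher--Mj--van Limbeek \cite{BFML} suggest, on the other hand, that no example should be expected inside a product of $p$-adic Lie groups.

Theorem~\ref{thm:Surface} comes from a much more general statement, which is our main result.

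\begin{thm}\label{thm:Main}
Let $\Lambda$ be a finite graph of chromatic number $n$. Then the right-angled Coxeter group $W_\Lambda$ and the right-angled Artin group $A_\Lambda$ are both isomorphic to discrete, undistorted subgroups of $\Aut(\TT)^n$.
\end{thm}

The point is to have local finiteness and a group action at the same time. Without local finiteness the result is classical: A.~Dranishnikov and T.~Januszkiewicz \cite{DrJa} showed that every finitely generated Coxeter group acts properly on a finite product of trees, dual to families of disjoint walls. Without equivariance, S.~Buyalo, A.~Dranishnikov and V.~Schroeder \cite{BDS} showed that every hyperbolic group embeds quasi-isometrically in a finite product of binary trees.

The theory of special cube complexes gives Theorem~\ref{thm:Main} a wide range of application. In the following statement the group is allowed to permute the factors.

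\begin{cor}\label{cor:Special}
Let $G$ be a group with a finite index subgroup that embeds in a finitely generated right-angled Artin or Coxeter group. Then $G$ acts properly on a finite product of trivalent trees. This applies in particular to:
\begin{enumerate}[(i)]
\item every finitely generated Coxeter group;
\item every hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, for instance the fundamental group of a closed hyperbolic $3$-manifold, or a finitely presented $C'(1/6)$ small cancellation group.
\end{enumerate}
In case (ii) the action can be chosen undistorted.
\end{cor}

The trees are constructed one at a time. Let $S$ be the vertex set of $\Lambda$. For $I \subseteq S$ and $g \in W_\Lambda$, let $|g|_I$ be the number of letters from $I$ in a reduced word for $g$. If $I$ is \textbf{independent}, meaning that no two of its elements are adjacent, then $|g|_I$ is the displacement of a base vertex in the tree dual to the walls of type $I$. That tree is usually locally infinite. The next result says that, after rescaling, it can be approximated by actions on a locally finite tree, with an error that is an arbitrarily small multiple of the word length.

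\begin{thm}\label{thm:OneTree}
Let $\Lambda$ be a finite graph with vertex set $S$ and let $I \subseteq S$ be a non-empty independent set. There exist a regular locally finite tree $T$, a vertex $o$ of $T$ and a constant $C$ such that, for every odd integer $N \geq 1$, the group $W_\Lambda$ has an action on $T$ satisfying
$$N|g|_I - C|g|_{S \setminus I} \leq d(o, go) \leq N |g|_I \qquad \text{for all } g \in W_\Lambda.$$
Each of these actions is equivariantly quasi-isometric to an action on $\TT$ with the same kernel.
\end{thm}

Let us describe the proof. A vertex of $T$ is a stack of cells, each of which holds a checksum. A generator in $I$ pushes a new cell, or pops the top cell if it has the right label and its checksum vanishes. Every generator adds to the checksums of the cells a random function of what it sees above them. A word has small displacement only if many checksums vanish while it is read. Checksums may vanish by chance, or for the formal reason that every random value involved occurs an even number of times. The key step (Proposition~\ref{prop:Spine}) shows that along a nested sequence of cells, a word of length $n$ can take advantage of formal cancellation only $O(\log^2 n)$ times. An induction over scales then controls all words at once.

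Several ingredients have antecedents. Random automorphisms of rooted trees, and the relations they satisfy, were studied by Ab\'ert--Vir\'ag \cite{AV} and Gamburd--Hoory--Shahshahani--Shalev--Vir\'ag \cite{GHSSV}. The use of a running random checksum over a bounded alphabet is inspired by L.~Schulman's tree codes \cite{Sch}. Making generators commute by restricting the registers that they read is the principle of W.~Zielonka's asynchronous automata \cite{Zie}. We use no result from those papers, and the proof of Theorem~\ref{thm:Main} is elementary.

Our construction uses infinitely many random parameters. It does not decide whether a closed hyperbolic surface group embeds in a cocompact lattice in a product of trees, nor whether it is linear over a global field of positive characteristic.

\section{Preliminaries}

\subsection{Right-angled groups}\label{sec:RA}

Let $\Lambda$ be a finite graph with vertex set $S$, without loops or multiple edges. The group $A_\Lambda$ is generated by $S$, subject to the relations $rs=sr$ for all adjacent $r, s$. The group $W_\Lambda$ is its quotient by the relations $s^2=1$. For $s \in S$ we set
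$$D(s) = \{r \in S \mid r \neq s \text{ and $r$ is not adjacent to } s\}.$$
Thus $r \in D(s)$ if and only if $s \in D(r)$. A word over $S$ is \textbf{reduced} if any two occurrences of the same letter $s$ are separated by a letter from $D(s)$. By Tits' solution of the word problem (see \cite[\S3.4]{Davis}), the reduced words are exactly the geodesic words of $W_\Lambda$, and two reduced words for the same element differ by exchanges of commuting letters. Hence $|g|_I$ is well defined for every $I \subseteq S$. It is the least number of letters from $I$ in a word for $g$. We write $|g| = |g|_S$, and we use the same notation for words.

For $I \subseteq S$, let $\Lambda^I$ be the graph obtained by adding a \textbf{twin} $t'$ for each $t \in I$. Two vertices of $\Lambda^I$ are adjacent if their images under the map $t' \mapsto t$ are adjacent in $\Lambda$. In particular $t$ and $t'$ are not adjacent, and $\Lambda^I$ has the same chromatic number as $\Lambda$. The first part of the following lemma is a well known way of passing from Artin groups to Coxeter groups; compare \cite{DaJa}.

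\begin{lem}\label{lem:Twins}\quad
\begin{enumerate}[(i)]
\item The assignment $s \mapsto ss'$ defines a homomorphism $A_\Lambda \to W_{\Lambda^S}$ that multiplies word lengths by $2$.
\item For $I \subseteq S$ and $m \geq 0$, the assignment $t \mapsto (tt')^m t$ for $t \in I$ and $s \mapsto s$ for $s \notin I$ defines a homomorphism $W_\Lambda \to W_{\Lambda^I}$, and takes reduced words to reduced words.
\end{enumerate}
\end{lem}
\begin{proof}
Both assignments respect the defining relations. Consider two successive occurrences of the same letter in the image of a geodesic word.

In (i) they come from successive occurrences of $s^{\pm 1}$, for some $s$. If the two exponents agree, the twin letter lies between them. Otherwise the geodesic word has a letter $r^{\pm 1}$ with $r \in D(s)$ in between. So the image is reduced.

In (ii), either they lie in the image of a single letter and are separated by the twin letter, or they come from two occurrences of some $s$ and are separated by the image of a letter from $D(s)$.
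\end{proof}

\subsection{A reduction to the trivalent tree}

\begin{lem}\label{lem:Trivalent}
Let $I$ be a finite set with $|I| \geq 2$ and let $V \neq 0$ be a finite $\FF_2$-vector space. Let $T$ be a tree in which the edges at each vertex are indexed by $I \times V$. Let $G$ act on $T$, and assume that for all $g \in G$, all vertices $v$ and all $t \in I$, there is $y \in V$ such that $g$ maps the edge $(t,x)$ at $v$ to the edge $(t, x+y)$ at $gv$, for all $x \in V$. Then the action is equivariantly quasi-isometric to an action on $\TT$ with the same kernel.
\end{lem}
\begin{proof}
Fix a complete flag of subspaces of $V$. Their cosets form a rooted binary tree with set of leaves $V$, on which $V$ acts by translations. Take a path with vertex set $I$, and join each of its vertices to the root of a copy of that binary tree. We obtain a finite tree $Y$ of maximal degree $3$ whose set of leaves is $I \times V$. Replace each vertex of $T$ by a copy of $Y$, and each edge of $T$ by an edge joining the corresponding leaves. By hypothesis $G$ acts on the resulting tree, with the same kernel as on $T$. Collapsing the copies of $Y$ is an equivariant quasi-isometry. All vertices now have degree $2$ or $3$, and paths consisting of vertices of degree $2$ have bounded length. Erasing those vertices yields $\TT$.
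\end{proof}

\subsection{Random functions}

Let $\Omega$ be a countable set, let $\FF$ be a finite set, and let $\omega \colon \Omega \to \FF$ have independent, uniformly distributed values. We shall often read finitely many values of $\omega$ in succession, choosing each argument as a function of the values already read. Conditionally on the outcome, the values that have not been read remain independent and uniform. An event is \textbf{decided by $m$ queries} if some such procedure determines whether it holds after reading at most $m$ values.

\begin{lem}\label{lem:Moments}
Let $\Omega_0 \subseteq \Omega$ be finite, let $\mathcal E$ be an event decided by $m$ queries, and let $\nu \geq 1$ be an integer. Assume that $\PP(\mathcal E \mid \omega|_A) \leq p$ for every $A \subseteq \Omega_0$ with $|A| \leq m\nu$, whatever the values on $A$. Then $X = \PP(\mathcal E \mid \omega|_{\Omega_0})$ satisfies $\EE(X^\nu) \leq p^\nu$.
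\end{lem}
\begin{proof}
Let $\omega_1, \dots, \omega_\nu$ be copies of $\omega$ that agree on $\Omega_0$ and are otherwise independent. Then $\EE(X^\nu)$ is the probability that all of them belong to $\mathcal E$. Run the procedure deciding $\mathcal E$ on $\omega_1, \dots, \omega_{i-1}$. This reveals the values of $\omega_i$ on a set $A \subseteq \Omega_0$ of size at most $m\nu$, and leaves its other values independent and uniform. Hence the conditional probability that $\omega_i \in \mathcal E$ is at most $p$.
\end{proof}

\section{Random actions of right-angled Coxeter groups on trees}

This section is devoted to the following result. Theorems~\ref{thm:OneTree} and~\ref{thm:Main} are derived from it in Section~\ref{sec:proofs}.

\begin{thm}\label{thm:Key}
Let $\Lambda$ be a finite graph with vertex set $S = I \sqcup J$, where $I$ is independent and $|I| \geq 2$. There exist an action of $W_\Lambda$ on a tree $T$ as in Lemma~\ref{lem:Trivalent}, a vertex $o$ and a constant $C$ such that
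$$|g|_I - C |g|_J \leq d(o, go) \leq |g|_I \qquad \text{for all } g \in W_\Lambda.$$
\end{thm}

\subsection{The standing hypotheses and notation}

We fix $\Lambda$, $I$ and $J$ as in Theorem~\ref{thm:Key}. Let $\FF$ be a finite field of characteristic $2$. Its order $q$ will be chosen in Section~\ref{sec:Sum}.

A \textbf{cell} is a pair $(t, x) \in I \times \FF^S$; we call $t$ its \textbf{label} and $x$ its \textbf{content}. The cell is \textbf{visible} to $s \in S$ if $t$ is not adjacent to $s$ (this includes the case $t=s$), or if $x(r) \neq 0$ for some $r \in D(s)$.

An \textbf{address} is a tuple $\alpha = (s; e_1, \dots, e_m)$ with $s \in S$, $m \geq 1$ and $e_i \in I \times \FF^{D(s)}$. We call $s$ its \textbf{letter} and $m$ its \textbf{length}. We also use a symbol $\varnothing$ of length $0$, which stands for the absence of an address. The \textbf{truncation} $\alpha^-$ is obtained by deleting $e_m$, with the convention that $\alpha^- = \varnothing$ if $\alpha$ has length at most $1$. A \textbf{table} is a function $\omega$ from the set of addresses to $\FF$.

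Let $\sigma = (t_1, x_1) \dots (t_n, x_n)$ be a finite sequence of cells. We think of the first cell as the top one. If some cell above the $i$-th is visible to $s$, and $v$ is the least index of such a cell, then the \textbf{address of $s$ at the $i$-th cell} is
$$\big(s; (t_v, x_v|_{D(s)}), \dots, (t_{i-1}, x_{i-1}|_{D(s)})\big).$$
Otherwise it is $\varnothing$. Given a table $\omega$, we define $\varphi_s(\sigma)$ by the following rule, applied to all $i$ simultaneously:
\begin{quote}
if the address $\alpha$ of $s$ at the $i$-th cell is not $\varnothing$, and if $t_i \neq t_{i-1}$, then add $\omega(\alpha)$ to the coordinate $x_i(s)$.
\end{quote}
The map $\varphi_s$ does not change the top cell, and it commutes with the deletion of the last cell. It changes only $s$-coordinates, and it reads only labels and coordinates in $D(s)$. Since $\FF$ has characteristic $2$, it follows that
\begin{equation}\label{eq:phi}
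\varphi_s^2 = 1, \qquad \text{and} \qquad \varphi_r\varphi_s = \varphi_s\varphi_r \ \text{ if $r$ and $s$ are adjacent.}
\end{equation}

A \textbf{stack} is a sequence $\sigma$ as above such that $x_i \neq 0$ whenever $i \geq 2$ and $t_i = t_{i-1}$. Let $T$ be the tree whose vertices are the stacks, each non-empty stack being joined to the one obtained by deleting its last cell. Let $o$ be the empty stack. We index the edges at $\sigma$ by $I \times \FF^S$: the edge to $\sigma\,(t,x)$ has index $(t,x)$, and if $\sigma \neq o$, the edge towards $o$ has the remaining index $(t_n, 0)$.

We let $s \in J$ act on stacks as $\varphi_s$. For $t \in I$, let $H_t$ be the set of stacks that do not begin with $(t,0)$. The other stacks are those of the form $(t,0)\,\sigma$ with $\sigma \in H_t$. We set
$$t \cdot \sigma = (t,0)\,\varphi_t(\sigma) \qquad \text{and} \qquad t \cdot \big((t,0)\,\sigma\big) = \varphi_t(\sigma) \qquad \text{for } \sigma \in H_t.$$

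\begin{lem}\label{lem:Action}
For every table $\omega$, these formulas define an action of $W_\Lambda$ on $T$ satisfying the hypotheses of Lemma~\ref{lem:Trivalent} with $V = \FF^S$.
\end{lem}
\begin{proof}
The map $\varphi_s$ preserves the set of stacks, since it leaves the $i$-th cell unchanged when $t_i = t_{i-1}$. Thus it is an automorphism of $T$ fixing $o$ and its neighbours. An element $t \in I$ inverts the edge between $o$ and $(t,0)$, and maps each of the two half-trees determined by that edge isomorphically onto the other. By \eqref{eq:phi}, the square of each generator acts trivially. It is clear from the formulas that each generator acts on the indices of the edges of a given label at a given vertex by a translation. That property is stable under composition.

Adjacent elements of $J$ commute by \eqref{eq:phi}. Let $s \in J$ be adjacent to $t \in I$. The cell $(t,0)$ is not visible to $s$, so that $\varphi_s((t,0)\,\sigma) = (t,0)\,\varphi_s(\sigma)$. Together with \eqref{eq:phi}, this shows that $s$ and $t$ commute. As $I$ is independent, there is no other relation to check.
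\end{proof}

\subsection{A reduction to patterns}

A \textbf{bracket} is a word together with a decomposition $t\, u_1 \dots u_m\, t$, where $t \in I$ and each $u_i$ is either a letter of $J$ or, recursively, a bracket. We call $t$ its \textbf{label}, and the brackets among the $u_i$ its \textbf{children}. Its \textbf{height} is $1$ if it has no child, and otherwise exceeds by $1$ the largest height of a child. A \textbf{pattern} is a bracket whose underlying word is reduced. The \textbf{nodes} of a pattern are the pattern itself, its children, their children, and so on; each of them is a pattern. A position $j$ in a pattern $\pi = s_1 \dots s_n$ is \textbf{inside} a node $Q$ if it lies strictly between the first and last positions of $Q$.

Given a table, we \textbf{run} $\pi$ as follows. Start with the empty sequence of cells and read $s_1, \dots, s_n$ in turn.
\begin{itemize}
\item If $s_j \in J$, apply $\varphi_{s_j}$.
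\item If $j$ is the first position of a node $Q$, apply $\varphi_{s_j}$ and then put $(s_j, 0)$ on top. This is the \textbf{cell of $Q$}.
\item If $j$ is the last position of $Q$, remove the cell of $Q$ from the top, whatever its content, and then apply $\varphi_{s_j}$.
\end{itemize}
The pattern is \textbf{valid} if every cell has content $0$ when it is removed.

When $\varphi_{s_j}$ is applied, the cells present are those of the nodes that have $j$ inside. For such a node $Q$, let $\alpha(j, Q)$ be the address of $s_j$ at the cell of $Q$, and let $x(j,Q)$ be the content of that cell just before $\varphi_{s_j}$ is applied. The following facts are restatements of the definitions.

\begin{description}
\item[(Run1)] If $j$ is inside no child of $Q$, then $\alpha(j,Q) = \varnothing$. If $j$ is inside the child $Q'$, then $\alpha(j, Q') = \alpha(j,Q)^-$. In that case $x(j,Q')|_{D(s_j)}$ is the vector in the last entry of $\alpha(j,Q)$ if $\alpha(j,Q) \neq \varnothing$, and is $0$ otherwise.

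\item[(Run2)] If $\alpha(j,Q) \neq \varnothing$ and the labels of $Q'$ and $Q$ differ, then $j$ adds $\omega(\alpha(j,Q))$ to the $s_j$-coordinate of the cell of $Q$. We then say that $j$ \textbf{writes} $\alpha(j,Q)$ to $Q$. Otherwise $j$ leaves that cell unchanged.

\item[(Run3)] The length of $\alpha(j,Q)$ is less than the height of $Q$. Moreover $\alpha(j,Q)$ and $x(j,Q)$ are the same in the run of $\pi$ as in the run of $Q$ alone.
\end{description}

In particular, the nodes of a valid pattern are valid, and the validity of a pattern of height $h$ depends only on the values of $\omega$ on addresses of length less than $h$.

\begin{lem}\label{lem:Reduction}
Let $\omega$ be a table such that $|\pi|_I \leq C |\pi|_J$ for every valid pattern $\pi$, where $C \geq 0$. Then $|g|_I - C|g|_J \leq d(o, go) \leq |g|_I$ for all $g \in W_\Lambda$.
\end{lem}
\begin{proof}
Let $s_1 \dots s_n$ be a reduced word for $g$, and apply $s_1, \dots, s_n$ successively to $o$. The final stack is $g^{-1}o$, so it has $d(o, go)$ cells. Each letter from $I$ creates or removes one cell. What happens to a cell does not depend on the cells below it. Therefore the subword that extends from the creation of a cell to its removal is a valid pattern, whose children correspond to the cells created directly on top of it. The maximal such subwords are disjoint, so together they contain at most $C|g|_J$ letters from $I$. The remaining letters from $I$ correspond to the cells of the final stack.
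\end{proof}

From now on $\omega$ is a random table, with independent and uniform values.

\subsection{If a pattern has a long spine then it is rarely valid}

Let $\pi$ be a pattern of height $h$ having exactly one node of height $\ell$, where $1 \leq \ell < h$. Every node of height greater than $\ell$ contains a node of height $\ell$, and distinct nodes of equal height are disjoint. Hence $\pi$ has exactly one node $Q_a$ of height $a$ for each $a \in [\ell, h]$. For $a > \ell$, the node $Q_{a-1}$ is a child of $Q_a$, and the other children of $Q_a$ have height less than $\ell$. We call $Q_\ell, \dots, Q_h$ the \textbf{$\ell$-spine} of $\pi$. An integer $a \in (\ell, h]$ is \textbf{free} if $Q_a$ and $Q_{a-1}$ have different labels.

\begin{prop}\label{prop:Spine}
Let $\pi$ be a pattern of length $n$ and height $h$, with an $\ell$-spine having $f$ free integers. Let $A$ be a set of addresses of length less than $\ell$ such that $A \cup \{\varnothing\}$ is stable under truncation. Set
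$$M = |S| \lceil \log_2(n+1) \rceil, \quad L = (M+1)(M+2), \quad B = 1 + hn(n^2+|A|+1).$$
Then, whatever the values of $\omega$ on $A$, we have
$$\PP(\pi \text{ is valid} \mid \omega|_A) \leq (qB)^L q^{-f}.$$
\end{prop}

\begin{proof}
We fix $\omega|_A$ and read the rest of the table by increasing height of the nodes. Set
$$E_a = A \cup \{\varnothing\} \cup \{\alpha(j,Q) \mid Q \text{ has height at most } a, \ j \text{ is inside } Q\},$$
and let $\mathcal F_a$ be the $\sigma$-field generated by these $\alpha(j,Q)$ and the values of $\omega$ on them. The addresses at a node are determined by the contents of the cells above it. Hence the addresses at the nodes of height at most $a$ are $\mathcal F_{a-1}$-measurable, and conditionally on $\mathcal F_{a-1}$ the values of $\omega$ outside $E_{a-1}$ are independent and uniform. For $a > \ell$, every element of $E_{a-1}$ has length at most $a-2$.

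We shall descend the spine while keeping track of a single equality between addresses. At each free integer, either that equality costs a factor $1/q$, or it can be exchanged for a simpler one. There will be at most $L$ exchanges.

\medskip \noindent
\textbf{Step 1.} \textit{The active positions.}

Call a position \textbf{deep} if it is inside $h$ nested nodes and its letter is not adjacent to the label of the smallest one. The heights of those nodes must be $1, \dots, h$, so a deep position is inside $Q_\ell$. Deep positions exist, because a node of height $1$ and label $t$ is reduced, and so contains a letter from $D(t)$. The cell of a node of height $1$ always has content $0$. Therefore, for $\ell < a \leq h$ and $j$ inside $Q_a$,
\begin{equation}\label{eq:deep}
\alpha(j, Q_a) \text{ has length } a-1 \quad \text{if and only if} \quad j \text{ is deep}.
\end{equation}
Let $j_0$ be the first deep position. The set of \textbf{active} positions is the smallest set containing $j_0$ and satisfying:
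\begin{enumerate}[(a)]
\item if $i$ is active, $j > i$ is inside $Q_\ell$ and $s_j \in D(s_i)$, then $j$ is active.
\end{enumerate}
This set does not depend on $\omega$, and all its elements are inside $Q_\ell$. Since $\pi$ is reduced, and by minimality, we also have:
\begin{enumerate}[(a)]
\setcounter{enumi}{1}
\item if $i$ is active, $j>i$ is inside $Q_\ell$ and $s_j = s_i$, then $j$ is active, and some active position between $i$ and $j$ has its letter in $D(s_j)$;
\item every active $j \neq j_0$ is preceded by an active position whose letter is in $D(s_j)$.
\end{enumerate}

\medskip \noindent
\textbf{Step 2.} \textit{Coincidences and their ranks.}

A \textbf{pointer} $p$ is either an element of $A \cup \{\varnothing\}$, or a pair $(i,Q)$ with $i$ inside the node $Q$. In the first case its height is $0$, its value $[p]$ is $p$ itself, and $p^-$ is the truncation of $p$. In the second case its height is that of $Q$, its value is $[p] = \alpha(i,Q)$, and we set $p^- = (i,Q')$ if $i$ is inside a child $Q'$ of $Q$, and $p^- = \varnothing$ otherwise. By (Run1) we have $[p^-] = [p]^-$. The set $E_{a-1}$ consists of the values of the pointers of height less than $a$.

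For $\ell < a \leq h$, a \textbf{coincidence of level $a$} is a pair $c = (j,p)$, where $j$ is active and $p$ is a pointer such that
\begin{itemize}
\item either $p$ has height less than $a$,
\item or $p = (i, Q_a)$ with $i < j$ and $s_i = s_j$.
\end{itemize}
It is \textbf{inner} if the second alternative occurs with $i$ active. It \textbf{holds} if $\alpha(j, Q_a) = [p]$. By \eqref{eq:deep} and the choice of $j_0$, if $(j,p)$ holds then $j \neq j_0$. For $a > \ell+1$, the pair $c^- = (j, p^-)$ is a coincidence of level $a-1$. It is inner if and only if $c$ is, and it holds whenever $c$ does.

For $\ell < a \leq h+1$ we add one more coincidence of level $a$, denoted by $*$. It holds if the cell of $Q_{a-1}$ has content $0$ when it is removed. We set $*^- = *$.

Let $\mu(m) = \lceil \log_2(m+1) \rceil$ be the number of binary digits of $m$, so that $\mu(\lfloor m/2 \rfloor) = \mu(m)-1$ for $m \geq 1$. For a set $X$ of positions, put
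$$\|X\| = \sum_{r \in S} \mu\big(\#\{i \in X \mid i \text{ is active and } s_i = r\}\big) \leq M.$$
The \textbf{rank} of $c = (j,p)$ is the pair $(U,V)$, where $U = \|\{i' \mid i' < j\}\|$, and where $V = 1 + \|\{i' \mid i < i' < j\}\|$ if $c$ is inner with $p = (i,Q_a)$, while $V=0$ if $c$ is not inner. The rank of $*$ is $(M+1, 0)$. Ranks are ordered lexicographically. The coincidences $c$ and $c^-$ have the same rank, and there are at most $L$ ranks below that of $*$.

\medskip \noindent
\textbf{Step 3.} \textit{Tested coincidences.}

Let $\ell < a \leq h$ and let $c$ be a coincidence of level $a+1$. We define a set $R(c)$ of positions inside $Q_a$ and a set $S(c) \subseteq S$.
\begin{enumerate}[(1)]
\item If $c = *$, then $R(c)$ consists of all positions inside $Q_a$, and $S(c) = S$.
\item If $c = (j, (i, Q_{a+1}))$ with $i$ inside $Q_a$, then $R(c)$ consists of the positions strictly between $i$ and $j$, and $S(c) = D(s_j)$.
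\item For every other $c = (j,p)$, the set $R(c)$ consists of the positions inside $Q_a$ that precede $j$, and $S(c) = D(s_j)$.
\end{enumerate}
For $r \in S(c)$, let $y_r$ be the total amount that the positions of $R(c)$ add to the $r$-coordinate of the cell of $Q_a$. If $c$ holds, then $y_r$ takes a prescribed $\mathcal F_{a-1}$-measurable value. In case (1) that value is $0$. In case (2) it is again $0$: by (Run1) the contents $x(i,Q_a)$ and $x(j,Q_a)$ agree on $D(s_j)$, and the position $i$ itself only affects the coordinate $s_j$. In case (3) we have $y_r = x(j,Q_a)(r)$, which is determined by $[p]$ in view of (Run1). Here $[p]$ is $\mathcal F_{a-1}$-measurable. This is clear if $p$ has height at most $a$. Otherwise $p = (i, Q_{a+1})$ with $i$ not inside $Q_a$, and $[p]$ only involves cells of nodes of height less than $\ell$.

We say that $c$ is \textbf{tested} if some address outside $E_{a-1}$, with letter $r \in S(c)$, is written to $Q_a$ by an odd number of positions of $R(c)$. This event is $\mathcal F_{a-1}$-measurable, and when it occurs, $y_r$ is uniform conditionally on $\mathcal F_{a-1}$. The event that $c$ holds is $\mathcal F_a$-measurable. We obtain
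\begin{equation}\label{eq:test}
\PP(c \text{ is tested and holds} \mid \mathcal F_{a-1}) \leq 1/q.
\end{equation}

\medskip \noindent
\textbf{Step 4.} \textit{Untested coincidences.}

\begin{claim*}
Let $a$ be free, and let $c$ be a coincidence of level $a+1$ that holds and is not tested. Then some coincidence of level $a$ and of strictly smaller rank holds.
\end{claim*}

Since $a$ is free and $Q_\ell \subseteq Q_{a-1}$, every active position $j$ with $\alpha(j,Q_a) \neq \varnothing$ writes that address to $Q_a$.

Assume first that $c = *$. By \eqref{eq:deep} we have $\alpha(j_0, Q_a) \notin E_{a-1}$. As $c$ is not tested, another position $j$ has the same address at $Q_a$. Then $j$ is deep, so $j > j_0$, and $j$ is active by (b). The coincidence $(j, (j_0, Q_a))$ is as required.

Assume now that $c = (j,p)$, so that $j \neq j_0$. We choose $r \in D(s_j)$ such that $R(c)$ contains an active position with letter $r$. If $c$ is inner, this is possible by (b). If $c$ is not inner, we take the letter $r$ provided by (c), and we observe that $R(c)$ then contains \emph{all} the active positions with letter $r$ that precede $j$. This is clear in case (3). In case (2) the position $i$ is not active, so by (a) no active position with letter $r$ precedes $i$.

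Let $j_1 < \dots < j_m$ be the active positions of $R(c)$ with letter $r$, and set $m' = \lfloor m/2 \rfloor + 1$. We assert that for some $e \in \{1, \dots, m'\}$,
\begin{equation}\label{eq:defect}
\alpha(j_e, Q_a) \in E_{a-1}, \quad \text{or} \quad \alpha(j_e, Q_a) = \alpha(i', Q_a) \text{ for some } i' \in R(c) \text{ with } i' < j_e.
\end{equation}
If not, the positions $j_1, \dots, j_{m'}$ write $m'$ distinct addresses to $Q_a$, all outside $E_{a-1}$. Any other position of $R(c)$ having one of those addresses has letter $r$ and comes after $j_1$. By (b) it is active, so it is one of $j_{m'+1}, \dots, j_m$. Since $m - m' < m'$, one of the $m'$ addresses is written exactly once. Thus $c$ is tested, a contradiction.

By \eqref{eq:defect}, some coincidence $c' = (j_e, p')$ of level $a$ holds, where either $p'$ has height less than $a$, or $p' = (i', Q_a)$ with $i' \in R(c)$. Let $(U,V)$ and $(U',V')$ be the ranks of $c$ and $c'$. Since $j_e < j$ we have $U' \leq U$.

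If $c$ is not inner, then exactly $m$ active positions with letter $r$ precede $j$, while only $e-1 \leq \lfloor m/2 \rfloor$ precede $j_e$. Hence $U' < U$. If $c$ is inner and $c'$ is not, then $V' = 0 < V$. If both are inner, then the positions between $i'$ and $j_e$ belong to $R(c)$, and at most $\lfloor m/2 \rfloor$ of them are active with letter $r$. Hence $V' < V$. This proves the claim.

\medskip \noindent
\textbf{Step 5.} \textit{The union bound.}

Assume that $\pi$ is valid. We construct coincidences $c_a$ of level $a$, all of which hold, for $a = h+1, h, \dots, \ell+1$. Set $c_{h+1} = *$. If $a$ is free and $c_{a+1}$ is not tested, let $c_a$ be given by the claim, and call $a$ an \textbf{exchange}. Otherwise set $c_a = c_{a+1}^-$. The rank drops at each exchange and is otherwise constant, so there are at most $L$ exchanges.

The sequence $(c_a)$ is determined by the list of the pairs $(a, c_a)$ for which $a$ is an exchange. There are at most $n^2 + |A| + 1$ pointers, hence at most $B^L$ possible lists. For a given list to arise, the coincidence $c_{a+1}$ must be tested and hold for every free $a$ that is not an exchange. There are at least $f-L$ such integers $a$. Applying \eqref{eq:test} to each of them in turn, we see that this has probability at most $q^{L-f}$. Summing over the lists finishes the proof.
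\end{proof}

\subsection{Conditioning on all the short addresses}

A pattern may contain many copies of the same short node, all of which are valid as soon as one of them is. For that reason we cannot simply average over the whole table. We shall instead treat the nodes of small height as already known, and this requires a version of Proposition~\ref{prop:Spine} in which all the short addresses are fixed.

For $k \geq 3$, set $\ell_k = \lceil 2k/3 \rceil$, and let $\mathcal G_k$ be the $\sigma$-field generated by the values of $\omega$ on the addresses of length less than $\ell_k$. A pattern is \textbf{$k$-thin} if it has height $k$, length at most $k^3$, and an $\ell_k$-spine with at least $k/7$ free integers.

\begin{cor}\label{cor:Thin}
For every $q$ there is $k_1$ with the following property. For each $k \geq k_1$, with probability at least $1 - 2^{-k}$, all $k$-thin patterns $\pi$ satisfy
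$$\PP(\pi \text{ is valid} \mid \mathcal G_k) \leq 2^k q^{-k/8}.$$
\end{cor}
\begin{proof}
The validity of a $k$-thin pattern $\pi$ is decided by $k^6$ queries. Let $A$ be a set of at most $k^9$ addresses of length less than $\ell_k$. Adding all their iterated truncations, we obtain a set of size at most $k^{10}$, to which we apply Proposition~\ref{prop:Spine}. We have $L = O(\log^2 k)$ and $\log B = O(\log k)$. Averaging over the added values, we get $\PP(\pi \text{ is valid} \mid \omega|_A) \leq q^{-k/8}$ as soon as $k$ is large enough in terms of $q$ and $|S|$.

By Lemma~\ref{lem:Moments} with $\nu = k^3$ and Markov's inequality, the required bound fails for $\pi$ with probability at most $2^{-k^4}$. A pattern is determined by its word, together with a mark on each letter from $I$ telling whether it opens or closes a node. So there are at most $(2|S|+1)^{k^3}$ patterns to consider, and $(2|S|+1)^{k^3} 2^{-k^4} \leq 2^{-k}$ for large $k$.
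\end{proof}

\subsection{The total weight of the valid patterns}\label{sec:Sum}

We now fix the constants, in the following order. Set
$$K = 64|I| \qquad \text{and} \qquad \delta = (2K)^{-3}.$$
Choose $\zeta \in (0, 1/4]$ and a power $q$ of $2$ such that
$$2K(2\zeta)^{1/7} \leq \delta/2 \qquad \text{and} \qquad 4Kq^{-1/8} \leq \delta/2.$$
Choose $k_0 \geq \max\{k_1, 21\}$ such that
\begin{equation}\label{eq:k0}
K\delta^{-1}e^{-k} + (8K+2)2^{-k} \leq 1 \qquad \text{for all } k \geq k_0.
\end{equation}
Finally, choose $\eta \in (0,1)$ such that $K^{k_0}|J|\eta \leq \zeta \delta^{k_0}$. In particular $2|J|\eta \leq \zeta$.

The \textbf{$k$-weight} of a word $w$ is
$$\wt_k(w) = 2^{|w|_I}\, \eta^{|w|_J}\, (1+1/k)^{|w|}.$$
It is multiplicative in $w$ and non-increasing in $k$. Let $Z_k$ be the total $k$-weight of the valid patterns of height $k$.

\begin{prop}\label{prop:Weights}
With positive probability, we have $Z_k \leq \zeta\delta^k$ for all $k \geq 1$.
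\end{prop}

\begin{proof}
We begin with a deterministic estimate. Let $m \leq k$ and assume that $Z_j \leq \zeta\delta^j$ for all $j \leq m$. Call a \textbf{filler} any finite sequence of letters from $J$ and of valid patterns of height at most $m$. The possible terms of a filler have total $k$-weight at most $2|J|\eta + \sum_{j \geq 1} \zeta\delta^j \leq 2\zeta \leq 1/2$. Hence the fillers have total $k$-weight at most $2$, and the non-empty ones at most $4\zeta$. The two end letters of a bracket, summed over all labels, have $k$-weight at most $16|I| = K/4$. We deduce the following.

\begin{description}
\item[(Enc)] Let $Q$ range over a set of patterns of total $k$-weight $w$, let $t$ range over $I$, and let $u, u'$ range over the fillers. Then the patterns $t\,u\,Q\,u'\,t$ have total $k$-weight at most $Kw$. Those for which $u$ is non-empty have total $k$-weight at most $2\zeta K w$.
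\end{description}

A pattern of height $1$ contains a letter from $J$, so that $Z_1 \leq (K/4) \cdot 4|J|\eta = K|J|\eta$. Moreover, as long as the required bound holds for all $j < k$, (Enc) gives $Z_k \leq KZ_{k-1}$. By the choice of $\eta$, it follows that $Z_k \leq K^k|J|\eta \leq \zeta\delta^k$ for all $k \leq k_0$, whatever the table.

Let now $k > k_0$ and write $\ell = \ell_k$. Let $Y_k$ be the total $k$-weight of the valid $k$-thin patterns. Let $\mathcal A_k$ be the event that $Z_j \leq \zeta\delta^j$ for all $j \leq \ell$. By (Run3), this event is $\mathcal G_k$-measurable, and so is the set of those $k$-thin patterns all of whose nodes of height at most $\ell$ are valid. On $\mathcal A_k$, that set has total $k$-weight at most $K^{k-\ell}Z_\ell \leq K^k\zeta$, by (Enc) applied along the spine. So if both $\mathcal A_k$ and the conclusion of Corollary~\ref{cor:Thin} hold, then
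$$\EE(Y_k \mid \mathcal G_k) \leq \zeta (2K)^k q^{-k/8} \leq 4^{-k}\zeta\delta^k.$$
By Markov's inequality, the event
$$\mathcal B_k = \mathcal A_k \cap \{Y_k > 2^{-k}\zeta\delta^k\}$$
has probability at most $2 \cdot 2^{-k}$. With positive probability, none of the events $\mathcal B_k$ with $k > k_0$ occurs. We fix a table with that property and argue by induction on $k$.

Let $k > k_0$ and assume that $Z_j \leq \zeta\delta^j$ for all $j < k$. Every valid pattern $\pi$ of height $k$ falls into one of four cases, and we bound the total $k$-weight in each of them.

\medskip \noindent
\textbf{Case (1).} \textit{$\pi$ has length greater than $k^3$.}
\medskip

By (Enc), the valid patterns of height $k$ have total $(k-1)$-weight at most $K\zeta\delta^{k-1}$. Moreover
$$\wt_k(\pi) = (1-k^{-2})^{|\pi|}\,\wt_{k-1}(\pi) \leq e^{-k}\,\wt_{k-1}(\pi).$$
So this case contributes at most $K\delta^{-1}e^{-k} \cdot \zeta\delta^k$.

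\medskip \noindent
\textbf{Case (2).} \textit{$\pi$ has at least two nodes of height $\ell$.}
\medskip

The smallest node containing two given nodes of height $\ell$ has two children of height at least $\ell$. It has the form $t\,u\,Q\,u'\,Q'\,u''\,t$ with three fillers. The possible nodes of that kind have total $k$-weight at most
$$\frac K 4 \cdot 2^3 \cdot \Big(\sum_{\ell \leq j < k} Z_j\Big)^2 \leq 8K\zeta^2\delta^{2\ell}.$$
The pattern $\pi$ is obtained from such a node by enclosing it fewer than $k$ times. Since $\sum_{i<k} K^i \leq K^k$, this case contributes at most
$$8K^{k+1}\zeta^2\delta^{4k/3} \leq 8K \cdot 2^{-k} \cdot \zeta\delta^k.$$

\medskip \noindent
\textbf{Case (3).} \textit{$\pi$ has an $\ell$-spine with fewer than $k/7$ free integers.}
\medskip

Since $k \geq 21$, at least $k/7$ integers $a \in (\ell, k]$ are not free. For such an $a$, write $Q_a = t\,u\,Q_{a-1}\,u'\,t$. The node $Q_{a-1}$ begins with $t$ and $\pi$ is reduced, so the filler $u$ is non-empty. We sum over the possible sets of non-free integers and apply (Enc) along the spine. This case contributes at most
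$$2^k K^k (2\zeta)^{k/7} Z_\ell \leq 2^{-k} \cdot \zeta\delta^k.$$

\medskip \noindent
\textbf{Case (4).} \textit{$\pi$ is $k$-thin.}
\medskip

The event $\mathcal A_k$ occurs and $\mathcal B_k$ does not. So this case contributes $Y_k \leq 2^{-k} \cdot \zeta\delta^k$.

\medskip
Adding the four contributions and using \eqref{eq:k0}, we obtain $Z_k \leq \zeta\delta^k$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Key}, \ref{thm:OneTree} and~\ref{thm:Main}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Key}]
Take a table as in Proposition~\ref{prop:Weights}, and the action provided by Lemma~\ref{lem:Action}. If $\pi$ is a valid pattern of height $k$, then $2^{|\pi|_I}\eta^{|\pi|_J} \leq Z_k \leq 1$. Hence $|\pi|_I \leq C|\pi|_J$ with $C = \log_2(1/\eta)$, and Lemma~\ref{lem:Reduction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:OneTree}]
The elements of $I$ and their twins form an independent set $I'$ in $\Lambda^I$, of size at least $2$. Apply Theorem~\ref{thm:Key} to $\Lambda^I$ and $I'$, to obtain $T$, $o$ and $C$. Write $N = 2m+1$, and let $W_\Lambda$ act on $T$ through the homomorphism $\iota$ of Lemma~\ref{lem:Twins}(ii). We have $|\iota(g)|_{I'} = N|g|_I$ and $|\iota(g)|_{S \setminus I} = |g|_{S \setminus I}$, which gives the required inequalities. The last assertion follows from Lemma~\ref{lem:Trivalent}.
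\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Partition $S$ into non-empty independent sets $I_1, \dots, I_n$. Let $T_i$, $o_i$ and $C_i \geq 0$ be given by Theorem~\ref{thm:OneTree} for $I_i$, and choose an odd integer $N \geq 1 + C_1 + \dots + C_n$. The corresponding actions satisfy
$$|g| \leq \Big(N - \sum_{i=1}^n C_i\Big)|g| \leq \sum_{i=1}^n d(o_i, go_i) \leq N|g| \qquad \text{for all } g \in W_\Lambda.$$
Thus the diagonal action on $T_1 \times \dots \times T_n$ is faithful and undistorted. It remains so when each $T_i$ is replaced by $\TT$. The assertion for $A_\Lambda$ follows from Lemma~\ref{lem:Twins}(i), since $\Lambda^S$ also has chromatic number $n$.
\end{proof}

\section{Surface groups and special groups}

It remains to deduce Theorem~\ref{thm:Surface} and Corollary~\ref{cor:Special}.

\begin{proof}[Proof of Theorem~\ref{thm:Surface}]
Let $\Lambda$ be the cycle with vertices $s_1, \dots, s_6$. Then $W = W_\Lambda$ is the group generated by the reflections in the sides of a right-angled hyperbolic hexagon. Its Euler characteristic is $1 - \frac 6 2 + \frac 6 4 = -\frac 1 2$. Set $I_1 = \{s_1, s_3, s_5\}$ and $I_2 = \{s_2, s_4, s_6\}$, and map $W$ onto $\FF_2^2$ by sending $I_1$ to $(1,0)$ and $I_2$ to $(0,1)$. This map is injective on the stabilizer of every point of the hyperbolic plane. Its kernel is therefore torsion-free. It also preserves the orientation and has Euler characteristic $-2$, so it is the fundamental group of the closed orientable surface of genus $2$. Every closed orientable surface of higher genus is a finite cover of that one. Thus all the groups under consideration are subgroups of finite index in $W$.

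The proof of Theorem~\ref{thm:Main} provides a faithful, undistorted action of $W$ on $\TT \times \TT$, coming from trees $T_1, T_2$ associated with $I_1, I_2$. Let $g \in W$ act trivially on the first factor, hence on $T_1$. For all $\gamma \in \langle I_1 \rangle$, Theorem~\ref{thm:OneTree} gives
$$N|\gamma g \gamma^{-1}|_{I_1} \leq C_1 |\gamma g \gamma^{-1}|_{I_2} \qquad \text{and} \qquad |\gamma g \gamma^{-1}|_{I_2} \leq |g|_{I_2}.$$
So $g$ has finitely many conjugates under $\langle I_1 \rangle$, and centralizes a subgroup of finite index in that group. As $\langle I_1 \rangle$ is a free product of three groups of order $2$, the element $g$ centralizes a discrete non-abelian free group of isometries of the hyperbolic plane. It then fixes the infinite limit set of that group pointwise, whence $g=1$. By symmetry, both projections are injective. Neither has discrete image on a surface subgroup, since a closed hyperbolic surface group is not virtually free.
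\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Special}]
By Theorem~\ref{thm:Main}, some subgroup $H$ of finite index in $G$ acts properly on $X = \TT^n$ for some $n$. The group $G$ acts by right translation on the set of maps $f \colon G \to X$ such that $f(hg) = hf(g)$ for all $h \in H$ and $g \in G$. That set is a product of $[G:H]$ copies of $X$. Evaluation at the identity is an $H$-equivariant Lipschitz map to $X$. Hence $H$ acts properly on the product, and so does $G$. Likewise, the action of $G$ is undistorted if the action of $H$ on $X$ is.

By Haglund--Wise \cite{HW2}, every finitely generated Coxeter group has a finite index subgroup that embeds in a finitely generated right-angled Coxeter group. This gives (i).

By I.~Agol \cite[Theorem~1.1]{Agol}, a hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex has a finite index subgroup that is the fundamental group of a compact special cube complex. By Haglund--Wise \cite{HW1}, after passing to a finite cover if necessary, such a complex admits a local isometry to the Salvetti complex of a finitely generated right-angled Artin group. Its fundamental group is therefore an undistorted subgroup of that Artin group. This gives (ii). The required actions on cube complexes exist for fundamental groups of closed hyperbolic $3$-manifolds by Kahn--Markovic \cite{KM} and Bergeron--Wise \cite{BW}, and for finitely presented $C'(1/6)$ groups by Wise \cite{Wise_small}.
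\end{proof}

\end{document}
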